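\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newtheorem{ltheorem}{Theorem}
\newtheorem{lcorollary}{Corollary}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
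\renewcommand{\thelcorollary}{\Alph{lcorollary}}
\numberwithin{equation}{section}

\begin{document}

\title{The exact H\"older regularity of the Lyapunov exponent\\ for random products of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the optimal local H\"older exponent of the Lyapunov exponent, in the Wasserstein metric, at every finitely supported measure on $\SL_2(\R)$ that is irreducible, has positive Lyapunov exponent and is not uniformly hyperbolic. It is the least of three numbers: one, the sum of the Frostman dimensions of the forward and backward stationary measures, and the critical exponent of a series counting exact conjugacies between products and inverses of products. No separation or Diophantine condition is assumed.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $a_1,a_2,\ldots$ be independent random matrices with a common compactly supported law $\mu$ on $\SL_2(\R)$. Furstenberg and Kesten~\cite{FKe} showed that their product grows at a deterministic rate: almost surely
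\[
 \lim_{n\to\infty}\frac1n\log\|a_n\cdots a_1\|=L(\mu).
\]
The number $L(\mu)$ is the \emph{Lyapunov exponent}. It can rarely be computed, and much of the theory is about the way it varies with $\mu$.

Continuity is due to Furstenberg and Kifer~\cite{FKi} when $\mu$ is \emph{irreducible}, that is, when no line is invariant under all of $\supp\mu$. This assumption was removed by Bocker and Viana~\cite{BV} and, in higher dimension, by Avila, Eskin and Viana~\cite{AEV}. Moduli of continuity at reducible measures are given in~\cite{DK,TV}.

Call $\mu$ \emph{non-elementary} if it is irreducible and $L(\mu)>0$. Near such a measure $L$ is H\"older continuous, by a theorem of Le Page~\cite{LP}, with an unspecified exponent. For the Anderson model at small disorder, exponents close to $1$ were obtained by Bourgain~\cite{Bo12} and by Hart and Vir\'ag~\cite{HV}. If $\mu$ is \emph{uniformly hyperbolic}, meaning that all products of $n$ matrices from its support have norm at least $ce^{cn}$ for some $c>0$, then $L$ is even analytic in the matrices~\cite{Rue}.

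Without uniform hyperbolicity there are limits to the regularity. The first was Halperin's example~\cite{ST}. Bezerra and Duarte~\cite{BD} turned it into a general theorem: at a finitely supported $\mu$ with $L(\mu)>0$ which is not uniformly hyperbolic, the H\"older exponent is at most $H(\mu)/L(\mu)$, where $H$ is the Shannon entropy. They asked whether this bound is sharp, whether it can be replaced by the sum of the dimensions of the two stationary measures, whether $H\ge L$ forces Lipschitz continuity, and whether such quantities also bound the regularity from below. In this paper we determine the exponent itself.

\subsection{Results}

Write $W$ for the $1$-Wasserstein distance defined by the matrix norm. We say that $L$ is \emph{$\alpha$-H\"older around $\mu$} if there are a compact neighborhood $K$ of $\supp\mu$ and $C<\infty$ such that
\[
 |L(\mu')-L(\mu'')|\le C\,W(\mu',\mu'')^\alpha
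\]
for all $\mu',\mu''\in\Prob(K)$ close enough to $\mu$. Let $\alpha_\mu$ be the supremum of such $\alpha\in(0,1]$.

A non-elementary $\mu$ has a unique stationary measure $\eta_\mu$ on the projective line $\bP^1$. Denote by $\mu^{-1}$ the image of $\mu$ under inversion. The \emph{forward} and \emph{backward} stationary measures are $\eta^+=\eta_\mu$ and $\eta^-=\eta_{\mu^{-1}}$. The \emph{Frostman dimension} of a measure $\eta$ is
\[
 \dim_F\eta:=\sup\Big\{s\ge0\colon \sup_{x,\,r>0}\ r^{-s}\eta(B(x,r))<\infty\Big\},
\]
and we put $d^\pm=\dim_F\eta^\pm$.

Identify each matrix with its negative, and let $\cG_\mu=\sum_{k\ge0}\mu^{*k}$ be the \emph{Green measure}. The \emph{resonance exponent} of two finitely supported measures is
\[
 \sigma(\mu_1,\mu_2):=\inf\Big\{s\ge0\colon \sum_{a}\cG_{\mu_1}(a)\,\cG_{\mu_2}(gag^{-1})\,\|a\|^{2s}=\infty\ \text{ for some } g\in\SL_2(\R)\Big\},
\]
with $\inf\emptyset=\infty$. Only exact identities between matrices contribute to this series. For $(\mu_1,\mu_2)=(\mu,\mu^{-1})$ they are the identities $a'ga=g$, where $a$ and $a'$ are products of matrices in $\supp\mu$.

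\begin{ltheorem}\label{thmA}
Let $\mu$ be a finitely supported non-elementary measure on $\SL_2(\R)$ which is not uniformly hyperbolic. Then
\[
 \alpha_\mu=\min\big\{1,\ d^++d^-,\ \sigma(\mu,\mu^{-1})\big\}.
\]
\end{ltheorem}

\begin{remark}\label{rem1}
The inequality $\ge$ holds for every finitely supported non-elementary $\mu$ and every compact $K$. In particular it applies when only the matrices are perturbed and the weights are kept fixed. The inequality $\le$ uses perturbations that add light atoms near the atoms of $\mu$, and is not claimed for the smaller class of perturbations with fixed weights.
\end{remark}

Theorem~\ref{thmA} rests on an intersection theorem for two arbitrary stationary measures. With $d$ the usual distance on $\bP^1$, set
\[
 m_g(\mu_1,\mu_2;r):=(\eta_{\mu_1}\times\eta_{\mu_2})\{(x,y)\colon d(gx,y)\le r\}.
\]

\begin{ltheorem}\label{thmB}
Let $\mu_1,\mu_2$ be finitely supported non-elementary measures on $\SL_2(\R)$, and
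\[
 \Theta:=\min\big\{1,\ d_1^++d_2^+,\ d_1^-+d_2^-,\ \sigma(\mu_1,\mu_2)\big\},
\]
where $d_i^\pm$ are the Frostman dimensions attached to $\mu_i$. Let $0<\alpha<\Theta$ and let $K$ be a compact set containing both supports. There is $C<\infty$ such that
\[
 m_g(\mu_1',\mu_2';r)\le C\,r^\alpha
\]
for all $g\in K$, all $r>0$ and all $\mu_i'\in\Prob(K)$ close enough to $\mu_i$. If $\alpha>\Theta$ and $K$ is large, this bound fails for $(\mu_1,\mu_2)$ itself or for $(\mu_1^{-1},\mu_2^{-1})$.
\end{ltheorem}

Let $s_2(\mu)$ be the infimum of the $s\ge 0$ for which $\sum_a\cG_\mu(a)^2\|a\|^{2s}$ diverges. When $\supp\mu$ generates a free semigroup, $\cG_\mu(a)$ is just the product of the weights of the letters of $a$.

\begin{lcorollary}\label{corA}
Under the assumptions of Theorem~\ref{thmA}:
\begin{enumerate}
\item $\alpha_\mu\le\dim\eta^++\dim\eta^-$;
\item $\alpha_\mu\le\log(1/p)/\log\lambda$ whenever a word of probability $p$ has spectral radius $\lambda>1$;
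\item $\alpha_\mu\ge\min\{1,d^++d^-,s_2(\mu)\}$, with equality if $\mu$ is invariant under inversion or under transposition.
\end{enumerate}
\end{lcorollary}

The lower bound also applies to random Schr\"odinger operators, at every disorder and every energy.

\begin{lcorollary}\label{corB}
Consider the Anderson model on $\Z$ with a non-constant potential taking finitely many values, and let $\mu_E$ be the law of its transfer matrix at energy $E$. The Lyapunov exponent and the integrated density of states are $\alpha$-H\"older near $E$ for every $0<\alpha<\min\{1,\,2\dim_F\eta_{\mu_E},\,\sigma(\mu_E,\mu_E^{-1})\}$.
\end{lcorollary}

\subsection{Relations with other dimensions}

The measures $\eta^\pm$ are exact dimensional and $\dim\eta^\pm\le H(\mu)/2L(\mu)$, see~\cite{HS}. For $\alpha_\mu$ as defined above, item~1 of Corollary~\ref{corA} answers Question~1 of~\cite{BD} affirmatively, and Theorem~\ref{thmA} gives the lower bound sought in Question~4. Item~2 answers Question~3 negatively. Indeed, give weight $\theta$ to $\operatorname{diag}(\theta^{-2},\theta^2)$ and split the remaining weight equally between two distinct irrational rotations. Then $L\le2\theta\log(1/\theta)$, so $H/L\to\infty$ as $\theta\to0$, while $\alpha_\mu\le1/2$.

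The Frostman dimensions are positive by Guivarc'h~\cite{Gu}. Rush~\cite{Rush} expressed them through a large deviation rate function. He also showed that a single Frostman dimension governs the H\"older spaces on which Le Page's contraction argument works. Theorem~\ref{thmA} reaches the sum of the two, unless there are resonances.

Resonances are a separate obstruction. Let $\mu$ be uniform on $\{A^{\pm1},B^{\pm1}\}$, where $A=\operatorname{diag}(\lambda,\lambda^{-1})$ and $B$ is its conjugate by the rotation of angle $\pi/4$. For large $\lambda$ these generate a Schottky group, and a reduced word of length $k$ has Green measure $\frac32\,3^{-k}$ and norm $\lambda^ke^{O(k)}$. Both $d^\pm$ and $s_2$ are asymptotic to $\log3/(2\log\lambda)$, so $\alpha_\mu$ is about half of $d^++d^-$.

Theorem~\ref{thmB} is a non-commutative counterpart of Furstenberg's intersection conjecture~\cite{Fu}, which was proved by Shmerkin~\cite{Sh} and Wu~\cite{Wu}. See~\cite{SU} for non-homogeneous self-similar measures. For uniformly hyperbolic M\"obius systems with a Diophantine condition, $L^q$ dimensions were studied by Usuki~\cite{Us}. Absolute continuity of convolutions of nonlinear self-conformal measures is proved in~\cite{ARW}, and separation conditions have been removed from the dimension formula for self-similar measures in~\cite{KK,OA}. The last three works describe typical points. For the H\"older exponent one needs a bound at the worst point, and the proof below does not use them.

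Two problems are left open.

\begin{question}
Is $L$ Lipschitz around $\mu$ when $d^++d^->1$ and $\sigma(\mu,\mu^{-1})>1$?
\end{question}

\begin{question}
Can the term $d^++d^-$ be dropped from Theorem~\ref{thmA} when $\supp\mu$ generates a free group?
\end{question}

\subsection{Sketch of the proof and organization}

An increment of $L$ is an integral of the logarithmic potential of $\eta^+\times\eta^-$. This reduces Theorem~\ref{thmA} to Theorem~\ref{thmB}.

If $d(gx,y)\le e^{-T}$, then two random walks in the hyperbolic plane travel together for a distance $T$. This gives products $a,b$ of size $T$ whose \emph{offset} $b^{-1}ga$ stays small. Borrowing a word from~\cite{BD}, we call $(a,b)$ a matching. Suppose that the total weight of the matchings decays like $e^{-\tau T}$ with $\tau<\Theta$. Conditioning on this rare event and passing to a limit, in the spirit of~\cite{Fu,Wu}, we obtain a stationary process of offsets with some law $\nu$. Each term of $\Theta$ now has its own role.

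Since $\tau<\sigma$, the measure $\nu$ has no atoms. This qualitative fact replaces any Diophantine condition. Since $\tau$ is smaller than both sums of Frostman dimensions, the expanding directions of the matchings are spread out, in both directions of time. Two distinct offsets cannot move apart both forward and backward over the same step, and this forces $\nu$ to have positive dimension. Bourgain's projection theorem then raises the dimension almost to $3$. On the other hand, a volume count bounds it by about $2+\tau$, and $\tau<1$.

The passage from positive dimension to almost full dimension follows B\'enard and He~\cite{BH}, who developed it for random walks on homogeneous spaces. The separation of nearby points by the adjoint action is a basic tool of Benoist and Quint~\cite{BQ}. The difference here is that the steps are neither independent nor independent of the position. We control them only through the extremality of $\tau$.

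\paragraph{Organization:} Sections~\ref{s2} and~\ref{s3} collect geometric and probabilistic preliminaries. Section~\ref{s4} defines $\tau$ and relates it to $m_g$. Section~\ref{s5} constructs $\nu$, and Section~\ref{s6}, the core of the paper, studies its dimension. Section~\ref{s7} connects $m_g$ with $L$. The results are proved in Section~\ref{s8}. The appendix derives the multislicing estimate used in Section~\ref{s6}.

\section{Basic definitions and general concepts}\label{s2}

\subsection{Preliminary definitions and notations}

\begin{itemize}
\item We work in $G=\SL_2(\R)/\{\pm I\}$. Points of $\bP^1$ are represented by unit vectors, and $d(x,y)=|x\wedge y|$. Balls are closed. The total mass of a measure $m$ is $|m|$. The constant $C$ may change from line to line.

\item The group $G$ acts on the hyperbolic plane $\bH^2$, whose boundary is $\bP^1$. Let $o$ be the point fixed by the rotations, and $|a|:=\dist(o,ao)=2\log\|a\|$. For $p\in\bH^2$ let $|p|=\dist(o,p)$, and let $z_p$ be the endpoint of the ray from $o$ through $p$ (arbitrary if $p=o$). Then $z(a):=z_{ao}$ is the image of the direction most expanded by $a$.

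\item For a unit speed geodesic line $\gamma$, the point of $\gamma$ nearest to $p$ is written $\gamma(\pr(p))$. If $\gamma(0)=o$ and $\gamma(+\infty)=y$, hyperbolic trigonometry gives
\begin{equation}\label{trig}
\begin{split}
 \tfrac12\big(|p|+|q|-\dist(p,q)\big)&=\min\{|p|,|q|,-\log d(z_p,z_q)\}+O(1),\\
 \max\{\pr(p),0\}&=\min\{|p|,-\log d(z_p,y)\}+O(1).
\end{split}
\end{equation}

\item The singular value decomposition gives
\begin{equation}\label{contract}
 d(ax,z(a))\le e^{-|a|}/d(x,z(a^{-1})).
\end{equation}
Apply this to $a$ and $ga$ with a common $x$, and apply \eqref{trig} to $gao$ and $bo$. As $g$ is $e^{|g|}$-Lipschitz on $\bP^1$, we get
\begin{equation}\label{align}
 d(g\,z(a),z(b))\le C\,e^{|g|+|b^{-1}ga|-|a|}.
\end{equation}

\item The space $\mathfrak{sl}_2\cong\R^3$ carries the Hilbert--Schmidt norm, and $G$ the corresponding left invariant Riemannian metric. If $X=aYa^{-1}$ and $z=z(a)$, then
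\begin{equation}\label{adjoint}
 \|X\|\le e^{|a|}\|Y\|,\qquad \|Xz\|\le\|Y\|,\qquad |z\wedge Xz|\le e^{-|a|}\|Y\|.
\end{equation}
For $\xi=(a,b)$ we write $f_\xi(g):=b^{-1}ga$. This map and its inverse are $e^{|a|}$-Lipschitz.

\item For $X\in\mathfrak{sl}_2\setminus\{0\}$, the quadratic form $z\wedge Xz$ has size comparable to $\|X\|$. Therefore
\begin{equation}\label{arcs}
 \{z\in\bP^1\colon |z\wedge Xz|\le r\|X\|\}\ \text{ lies in two arcs of length } C\sqrt r .
\end{equation}
\end{itemize}

\subsection{Paths near a geodesic}

A short path cannot avoid many points of a geodesic along which it travels. Estimates of this kind are used for random walks on Fuchsian groups in~\cite{GL}.

\begin{lemma}\label{paths}
Let $p_0,\ldots,p_\ell\in\bH^2$ satisfy $\dist(p_{k-1},p_k)\le D$, and let $\gamma$ be a geodesic line. Let $t_1<\cdots<t_J$ have gaps at least $D+1$, with $\pr(p_0)\le t_1$ and $\pr(p_\ell)\ge t_J+1$. There are $k_1\le\cdots\le k_J$ such that the distances $r_j=\dist(p_{k_j},\gamma(t_j))$ satisfy
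\[
 \sum_{j=1}^Je^{r_j}\le C\ell,\qquad\text{and hence}\qquad\prod_{j=1}^Je^{r_j}\le(C\ell/J)^J .
\]
The constant $C$ depends only on $D$.
\end{lemma}

\begin{proof}
Let $v_j$ be the first index with $\pr\ge t_j+1$, and $u_j$ the last earlier index with $\pr\le t_j$. Then $u_{j+1}\ge v_j$, and $|\pr(p_k)-t_j|\le D+1$ for $u_j\le k\le v_j$. Among these $k$, let $k_j$ minimize the distance from $p_k$ to $\gamma$, and call this distance $R_j$. At distance $R$ from $\gamma$ the gradient of $\pr$ has norm $1/\cosh R$. Each step between $u_j$ and $v_j$ thus changes $\pr$ by at most $Ce^{-R_j}$. So $e^{R_j}\le C(v_j-u_j)$. Since $r_j\le R_j+D+1$, the first bound follows by summing, and the second by the inequality of arithmetic and geometric means.
\end{proof}

\section{Random products of matrices}\label{s3}

In this section $\mu$ is finitely supported and non-elementary, and $K\supset\supp\mu$ is compact. The position of the random walk at time $k$ is $a_{(k)}=a_1\cdots a_k$.

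\subsection{Large deviations}

Le Page's contraction estimate (see~\cite[Chapter V]{BL}) says that
\[
 \sup_{x\in\bP^1}\int\|ax\|^{-2\beta}\,d\mu^{*k_0}(a)<1
\]
for some $\beta\in(0,1)$ and $k_0\in\N$. It persists, uniformly, for $\mu'$ in a neighborhood $\mathcal U$ of $\mu$ in $\Prob(K)$. For such $\mu'$ the Markov operator on $C^\beta(\bP^1)$ has a spectral gap, with simple leading eigenvalue $1$. The stationary measure is unique, and Furstenberg's formula
\begin{equation}\label{furst}
 L(\mu')=\iint\log\|ax\|\,d\mu'(a)\,d\eta_{\mu'}(x)
\end{equation}
holds. By submultiplicativity and Markov's inequality, there is $c>0$ with
\begin{equation}\label{ldp}
 \mu'^{*k}\{a\colon|a|\le t\}\le Ce^{\beta t-ck}\qquad(\mu'\in\mathcal U,\ k\ge0,\ t\ge0).
\end{equation}

\begin{proposition}\label{lengths}
There are $C,\Lambda$ such that for all $\mu'\in\mathcal U$ and $t\ge1$:
\begin{enumerate}
\item $\cG_{\mu'}\{|a|\le t\}\le Ct$ and $\sum_{k>\Lambda t}\mu'^{*k}\{|a|\le2t\}\le e^{-3t}$;
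\item the limit $x=\lim_kz(a_{(k)})$ exists almost surely and has law $\eta_{\mu'}$. For $k=\lceil\Lambda t\rceil$, outside an event of probability $e^{-3t}$, we have $|a_{(k)}|\ge2t$ and $d(z(a_{(k)}),x)\le e^{-2t}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Item 1 follows by summing \eqref{ldp}. By \eqref{ldp} again, outside an event of probability $Ce^{-ck/2}$ we have $|a_{(j)}|\ge cj/2\beta$ for all $j\ge k$. By \eqref{trig}, $d(z(a_{(j)}),z(a_{(j+1)}))\le Ce^{-|a_{(j)}|}$. This gives the convergence and the bounds in item 2 for large $\Lambda$. The law of the limit is stationary by \eqref{align}.
\end{proof}

\subsection{Green measure and Frostman dimension}

Since $\eta_\mu$ has no atoms, \eqref{contract} gives a constant $C$, depending on $\mu$, such that
\begin{equation}\label{shadow}
 (a_*\eta_\mu)\big(B(z(a),Ce^{-|a|})\big)\ge\tfrac12\qquad\text{for all }a\in G.
\end{equation}
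We use this together with $\eta_\mu=\int a_*\eta_\mu\,d\mu^{*k}(a)$. Put $\Phi(t):=\sup_x\eta_\mu(B(x,e^{-t}))$, and note that $\Phi(t)\ge e^{-t}/C$.

\begin{proposition}\label{onewalk}
\leavevmode
\begin{enumerate}
\item If $|p|=t$, then $\cG_\mu\{a\colon\dist(ao,p)\le u\}\le C(1+t)e^{2u}\Phi(t)$.
\item $\Phi(t)=\exp(-t\dim_F\eta_\mu+o(t))$ as $t\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Item 1. If $u>t$ or $t<1$, use the first bound in Proposition~\ref{lengths}. Otherwise the elements in question satisfy $t-u\le|a|\le2t$ and $d(z(a),z_p)\le Ce^{u-t}$. By \eqref{shadow}, for each $k$ their $\mu^{*k}$-measure is at most $2\eta_\mu(B(z_p,Ce^{u-t}))\le Ce^u\Phi(t)$. Sum over $k\le\Lambda t$. The remaining $k$ contribute at most $e^{-3t}$.

Item 2. The upper bound is the definition of $\dim_F$. For the lower bound fix a large $n$, let $T=Jn$, and let $\gamma$ run from $o$ to some $y\in\bP^1$. Suppose that the limit of the walk lies in $B(y,e^{-T-C})$. Outside an event of probability $e^{-3T}$, Lemma~\ref{paths} applies to the path $a_{(k)}o$, $k\le\lceil\Lambda T\rceil$, with $t_j=jn$. It gives $\prod e^{r_j}\le(Cn)^J$.

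Set $k_0=r_0=0$ and $a^j=a_{(k_{j-1})}^{-1}a_{(k_j)}$. Let $p_j$ be the point at distance $n$ from $o$ in the direction of $a_{(k_{j-1})}^{-1}\gamma(jn)$. Then $\dist(a^jo,p_j)\le r_{j-1}+r_j$, so
\[
 \prod_je^{-3\dist(a^jo,p_j)}\ge(Cn)^{-6J}.
\]
Sum the left side over all choices of $k_1\le\cdots\le k_J$ and take expectations. The point $p_j$ depends only on the earlier pieces, so by item 1 the result is at most $(Cn\Phi(n))^J$. Thus
\[
 \Phi(Jn+C)\le(Cn^7\Phi(n))^J+e^{-3Jn}.
\]
The last term is negligible compared with the left side. Letting $J\to\infty$ gives $n\dim_F\eta_\mu\ge-\log(Cn^7\Phi(n))$, as required.
\end{proof}

\section{Counting matchings}\label{s4}

From now on $\mu_1,\mu_2$ are as in Theorem~\ref{thmB}, with Green measures $\cG_1,\cG_2$. We write $a$ for products of the first walk and $b$ for products of the second.

\begin{definition}
A pair $(a,b)$ is a \emph{$(t,u)$-matching at $g$} if
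\[
 |g|\le u,\qquad \big||a|-t\big|\le u,\qquad |b^{-1}ga|\le u .
\]
Let $M(t,u)$ be the supremum over $g$ of the $\cG_1\times\cG_2$-measure of these pairs. The \emph{matching exponent} $\tau(\mu_1,\mu_2)$ is the supremum of the real $\alpha$ for which there is $Q>0$ with
\[
 M(t,u)\le Q\,e^{-\alpha t+Qu}\qquad\text{for all }t,u\ge0 .
\]
\end{definition}

For a matching, $\big||b|-t\big|\le3u$. Hence $M(t,u)\le C(1+t+u)^2$ and $\tau(\mu_1,\mu_2)\ge0$.

\begin{proposition}\label{stable}
The upper bound of Theorem~\ref{thmB} holds for $0<\alpha<\min\{1,\tau(\mu_1,\mu_2)\}$.
\end{proposition}

\begin{proof}
Take $\alpha<\alpha'<\tau(\mu_1,\mu_2)$, and let $Q$ correspond to $\alpha'$. For a large $n$ put
\[
 \psi(g,a,b):=\exp\Big(-(Q+1)\big(|g|+\big||a|-n\big|+|b^{-1}ga|\big)\Big).
\]
Summing the bound on $M(n,u)$ over integers $u$ gives
\begin{equation}\label{block}
 \sup_g\iint\psi(g,a,b)\,d\cG_1(a)\,d\cG_2(b)\le Ce^{-\alpha'n},
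\end{equation}
with $C$ independent of $n$. We have $\psi\le e^{n-(|a|+|b|)/2}$. So by \eqref{ldp}, for fixed $n$, the series over convolution powers in \eqref{block} converges uniformly in $g$ and in the measures. The functions $\psi(g,\cdot,\cdot)$ are equicontinuous. Hence \eqref{block}, with $2C$ in place of $C$, holds for all $\mu_i'\in\Prob(K)$ in a neighborhood of $\mu_i$ that depends on $n$.

Run the two walks with laws $\mu_1',\mu_2'$ independently, and let $x,y$ be their limits. Let $g\in K$ and $T=Jn$, and suppose that $d(gx,y)\le e^{-T-C}$. Let $\gamma$ run from $o$ to $y$. By Proposition~\ref{lengths}, \eqref{trig} and \eqref{align}, outside an event of probability $2e^{-3T}$ both paths $ga_{(k)}o$ and $b_{(k)}o$ have $\pr\ge T+1$ at time $\lceil\Lambda T\rceil$. Apply Lemma~\ref{paths} to each, with $t_j=jn$. This cuts the walks into pieces $a^j,b^j$, with distances $r_j,r_j'$. Put $g_0=g$, $r_0=|g|$ and $g_j=(b^j)^{-1}g_{j-1}a^j$. Then
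\[
 |g_j|\le r_j+r_j',\qquad\big||a^j|-n\big|\le r_{j-1}+r_j .
\]
It follows that $\prod_j\psi(g_{j-1},a^j,b^j)\ge n^{-CJ}$, with $C$ independent of $n$. Summed over all ways of cutting the walks, this product has expectation at most $(2Ce^{-\alpha'n})^J$ by \eqref{block}. Therefore
\[
 m_g(\mu_1',\mu_2';e^{-Jn-C})\le\big(n^{C}e^{-\alpha'n}\big)^J+2e^{-3Jn}.
\]
It remains to fix $n$ so large that $n^Ce^{-\alpha'n}\le e^{-\alpha n}$.
\end{proof}

The next proposition bounds the weight of the matchings that start in a prescribed direction.

\begin{proposition}\label{spread}
Let $0\le\tau\le\min\{1,\tau(\mu_1,\mu_2)\}$ and $u=o(T)$. Uniformly in $g\in G$, $y\in\bP^1$ and $0\le t\le T$, the $(T,u)$-matchings at $g$ with $d(z(a),y)\le e^{-t}$ have $\cG_1\times\cG_2$-measure at most
\[
 \exp\big(-(d_1^++d_2^+)\,t-\tau\,(T-t)+o(T)\big).
\]
\end{proposition}

\begin{proof}
For $t\le3u+C$ this follows from the definition of $\tau(\mu_1,\mu_2)$. Assume that $t$ is larger. The measure in question is a sum over pairs of words. Pairs with a word longer than $\Lambda T$ contribute at most $CTe^{-3T}$, which is negligible because $d_i^+\le1$.

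Let $\gamma$ run from $o$ to $y$. The paths $a_{(k)}o$ and $g^{-1}b_{(k)}o$ start with $\pr\le u$ and end with $\pr\ge t-2u-O(1)$. Apply Lemma~\ref{paths} with $J=1$ and $t_1=t-2u-C$. It splits the words as $a=a'a''$ and $b=b'b''$, where $a'o$ is within $o(T)$ of $\gamma(t)$ and $b'o$ is within $o(T)$ of $g\gamma(t)$. By Proposition~\ref{onewalk}, such pairs $(a',b')$ have measure at most $e^{-(d_1^++d_2^+)t+o(T)}$. For each of them, $(a'',b'')$ is a $(T-t,o(T))$-matching at $b'^{-1}ga'$. These matchings have measure at most $e^{-\tau(T-t)+o(T)}$.
\end{proof}

\section{A stationary process of matchings}\label{s5}

We now pass from long matchings to a single measure on $G$ which is preserved by matchings of every large size, at almost the optimal cost.

\begin{proposition}\label{process}
Assume $\tau:=\tau(\mu_1,\mu_2)<1$. There is $C_0$ with the following property. For every $\eps\in(0,1/2)$ there are $\nu\in\Prob(G)$ and $\chi>0$ and, for large $T\in\chi\N$, random elements $g$, $\xi=(a,b)$, $g'=f_\xi(g)$ and an event $\cE_T$ with $\Pr(\cE_T)\to1$, such that:
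\begin{enumerate}
\item $g$ and $g'$ have law $\nu$, the pair $\xi$ takes at most $e^{C_0T}$ values, and $|a|\le C_0T$;
\item on $\cE_T$, the pair $\xi$ is a $(T,u)$-matching at $g$, where $u=o(T)$;
\item the law of $(g,\xi)$ restricted to $\cE_T$ is at most $\nu\times w$, where
\[
 w(a,b):=e^{(\tau+\eps)T}\,\cG_1(a)\,\cG_2(b);
\]
\item $\limsup_T\Pr(g=g'=v)\ge\nu(\{v\})^2$ for every $v\in G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\eps_1=\eps/6$, and let $n$ be large in terms of $\eps$.

\emph{Step 1: strings.} For every $Q$ there are $t,u$ with $M(t,u)>Qe^{-(\tau+\eps_1)t+Qu}$. Since $M(t,u)\le C(1+t+u)^2$, we have $t\to\infty$ and $u=o(t)$ as $Q\to\infty$. For each such $t$ choose $g_0$ at which the matchings have measure at least $2e^{-(\tau+\eps_1)t}$. By Proposition~\ref{lengths}, the matching pairs of words of length at most $\Lambda t$ have total weight at least $e^{-(\tau+\eps_1)t}$.

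For such a pair let $\gamma$ run from $o$ through $bo$. Apply Lemma~\ref{paths} to the paths $g_0a_{(k)}o$ and $b_{(k)}o$, taking for $t_j$ the multiples of $n$ in $[u,t-4u-1]$. Call $t_j$ \emph{good} if both distances are at most $R:=2\log n$. At most $Ct/n^2$ of the $t_j$ are not good.

Merge the two words into one string $s_1\cdots s_N$ over the alphabet $\mathcal A=\supp\mu_1\sqcup\supp\mu_2$. Write the letters of $a$ up to the first good point, then those of $b$ up to that point, then those of $a$ up to the second good point, and so on. End with the remaining letters of $a$ and then those of $b$. Define $g_k=g_{k-1}s_k$ if $s_k$ is of the first type, and $g_k=s_k^{-1}g_{k-1}$ if it is of the second.

Call $k$ a \emph{junction} if $s_k$ is of the second type and $s_{k+1}$ of the first. As $n>2R$, the junctions correspond to the good points, with the possible exception of the first and the last. So there are at least $(1-2\eps_1)t/n$ junctions, and:
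\begin{itemize}
\item[(J)] $|g_k|\le2R$ at each junction. The product $a'$ of the letters of the first type between a junction and the $j$-th following one satisfies $|a'|\ge jn-2R$.
\end{itemize}

Let $P$ be the Markov chain on $\mathcal A$ which changes type with probability $1/n$ and then draws a letter from $\mu_1$ or $\mu_2$. Start it with a uniform type. The $P$-probability of one of our strings is the weight of its pair of words times a factor at least
\[
 \tfrac12(1-1/n)^{2\Lambda t}\,n^{-2t/n-3}\ge e^{-\eps_1t}.
\]
Hence for some length $N\le2\Lambda t$ our strings of length $N$ have $P$-probability at least $e^{-(\tau+3\eps_1)t}$. Condition $P$ on this set. The conditioned law has relative entropy at most $(\tau+3\eps_1)t$ with respect to $P$.

\emph{Step 2: the limit.} Shift the conditioned string by a uniform random time, and let $t\to\infty$ along a subsequence. We obtain a stationary process $(s_k,g_k)_{k\in\Z}$ with values in the compact space $\mathcal A\times(G\cup\{\infty\})$. We may assume that $t/N\to\vartheta\in(0,\infty)$. The recursion for $g_k$ (which fixes $\infty$) and property (J) are closed conditions, so they hold almost surely. The frequency $\lambda$ of junctions is at least $(1-2\eps_1)\vartheta/n$.

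Let $\omega=(s_k,g_k)_{k\le0}$ be the past, and put
\[
 \mathcal I:=\E\log\frac{\Pr(s_1\mid\omega)}{P(s_0,s_1)}=\sup_\varphi\ \E\Big[\varphi(\omega,s_1)-\log\sum_{s\in\mathcal A}P(s_0,s)e^{\varphi(\omega,s)}\Big]\ge0 .
\]
This is the variational formula for relative entropy, and it suffices to take continuous $\varphi$ that depend on finitely many coordinates. In the finite system $g_k$ is a function of $s_1,\ldots,s_k$. By the chain rule, the bracketed expectations at the various times therefore add up to at most $(\tau+3\eps_1)t$. Passing to the limit,
\[
 \mathcal I\le(\tau+3\eps_1)\vartheta<(\tau+\eps)\,n\lambda .
\]
Invariant events are measurable with respect to the past, so $\mathcal I$, like $\lambda$, is the average of its values on the ergodic components. Replace the process by an ergodic component on which $\mathcal I<(\tau+\eps)n\lambda$. Then $\lambda>0$, so $g_k\ne\infty$ almost surely by (J). Let $\nu$ be the law of $g_0$.

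\emph{Step 3: long blocks.} Let $a$ and $b$ be the ordered products of the letters of the first and second type among $s_1,\ldots,s_\ell$. Put $g=g_0$ and $g'=g_\ell=b^{-1}ga$. By Kingman's theorem $|a|/\ell$ converges almost surely to a constant $\chi$, and $\chi\ge n\lambda$ by (J). Set $T=\chi\ell$. Since $g$ and $g'$ have the fixed law $\nu$, item 2 holds with probability tending to one for a suitable $u=o(T)$. By Birkhoff's theorem, so does
\begin{equation}\label{dom}
 \Pr(s_1\cdots s_\ell\mid\omega)\le e^{(\tau+\eps)T}\prod_{k=1}^{\ell}P(s_{k-1},s_k).
\end{equation}
Let $\cE_T$ be the event that both hold. Under $P$, given that $k$ of the $\ell$ letters have the first type, $(a,b)$ has law $\mu_1^{*k}\times\mu_2^{*(\ell-k)}\le\cG_1\times\cG_2$. This proves item 3. Item 4 follows from the mean ergodic theorem.

Finally, $|a|,|b|\le2T$ on $\cE_T$, and one of the two types has at least $\ell/2$ letters. By \eqref{dom} and \eqref{ldp}, $\frac12\le Ce^{2T+2\beta T-c\ell/2}$ for large $\ell$. So $\ell/T=1/\chi$ is bounded independently of $\eps$, and item 1 follows.
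\end{proof}

\section{Dimension of the offsets}\label{s6}

The goal of this section is the following bound.

\begin{theorem}\label{core}
$\min\{\tau(\mu_1,\mu_2),\tau(\mu_1^{-1},\mu_2^{-1})\}\ge\Theta$.
\end{theorem}

Inverting both measures does not change $\Theta$. We may thus assume that the minimum is $\tau:=\tau(\mu_1,\mu_2)$. Throughout the section we suppose, for a contradiction, that $\tau<\Theta$, and we put
\[
 \kappa:=\min\{d_1^++d_2^+,\ d_1^-+d_2^-\}-\tau>0 .
\]
Fix a small $\eps>0$, take the objects of Proposition~\ref{process}, and write $\rho=e^{-T}$. Asymptotic notation refers to $T\to\infty$ with $\eps$ fixed.

Let $\Xi^+(h)$ be the set of values $(a,b)$ of $\xi$ which are $(T,u+1)$-matchings at $h$. Let $\Xi^-(h)$ be the set of values for which $(a^{-1},b^{-1})$ is a $(T,u+1)$-matching at $h$. On $\cE_T$ we have $\xi\in\Xi^+(g)\cap\Xi^-(g')$. Apply Proposition~\ref{spread} to $(\mu_1,\mu_2)$ and to $(\mu_1^{-1},\mu_2^{-1})$. For large $T$, all $h,y$ and all $\rho\le r\le1$, it gives
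\begin{equation}\label{nc}
 w\big\{\xi\in\Xi^\pm(h)\colon d(z(a^{\pm1}),y)\le r\big\}\le\rho^{-2\eps}r^\kappa .
\end{equation}
In particular $w(\Xi^\pm(h))\le\rho^{-2\eps}$.

\begin{definition}
Let $s(\nu)$ be the supremum of the $s\ge0$ for which there are measures $\nu_\delta\le\nu$, with $|\nu_\delta|\to1$ as $\delta\to0$, such that $\nu_\delta(B(h,\delta))\le\delta^s$ for all $h\in G$.
\end{definition}

\subsection{Absence of atoms}

\begin{lemma}\label{atoms}
If $\tau+\eps<\sigma(\mu_1,\mu_2)$, then $\nu$ has no atoms.
\end{lemma}

\begin{proof}
Let $v$ be an atom. The equality $g=g'=v$ means that $b=vav^{-1}$. By items 2--4 of Proposition~\ref{process}, for infinitely many $T$,
\[
 \sum_{||a|-T|\le u}\cG_1(a)\,\cG_2(vav^{-1})\ge\tfrac12\nu(\{v\})\,e^{-(\tau+\eps)T}.
\]
Since $\|a\|^{2s}=e^{s|a|}$, the series defining $\sigma$ diverges for every $s>\tau+\eps$, contrary to the assumption.
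\end{proof}

\subsection{Positive dimension}

\begin{proposition}\label{positive}
If $\nu$ has no atoms and $\eps<\kappa/100$, then $s(\nu)\ge\kappa/(30C_0)$.
\end{proposition}

\begin{proof}
Put $\theta=\kappa/10$. For $0<r\le1$ let $r'=re^{-C_0T}$, and consider the random balls and the ratio
\[
 B=B(g,r),\qquad B'=B(g',r'),\qquad Z_r=\nu(B')/\nu(B).
\]
Since $|a|\le C_0T$, we always have $f_\xi^{-1}B'\subset B$.

\emph{Step 1: the ratio is usually small.} We claim that
\begin{equation}\label{ratio}
 \lim_{T\to\infty}\ \limsup_{r\to0}\ \Pr(Z_r>\rho^\theta)=0 .
\end{equation}
For each value of $\xi$, let $\pi_\xi$ be the law of $g$ restricted to the part of $\cE_T$ where this value is taken. Then $\pi_\xi\le w(\xi)\nu$. Also $(f_\xi)_*\pi_\xi=q_\xi\nu$ for some density $q_\xi\le1$, which vanishes at $h$ unless $\xi\in\Xi^-(h)$. Let $\mathcal B_r$ be the part of $\cE_T$ on which
\begin{equation}\label{three}
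 Z_r>\rho^\theta,\qquad q_\xi(g')\ge\rho^\theta w(\xi),\qquad\int_{B'}\min\{q_\xi,q_\xi(g')\}\,d\nu\ge\tfrac12q_\xi(g')\nu(B').
\end{equation}
On $\cE_T$, the second condition fails with probability at most $\rho^\theta\sup_hw(\Xi^-(h))\le\rho^{\theta-2\eps}$. For fixed $T$, the third fails with probability tending to $0$ with $r$, by the Besicovitch differentiation theorem. So it suffices to bound $\Pr(\mathcal B_r)$.

The integral in \eqref{three} is at most $\pi_\xi(B)\le w(\xi)\nu(B)$. Hence on $\mathcal B_r$
\begin{equation}\label{qup}
 q_\xi(g')\le2\rho^{-\theta}w(\xi).
\end{equation}
On $\mathcal B_r$, draw a second point $h'$ from the normalized restriction of $\min\{q_\xi,q_\xi(g')\}\nu$ to $B'$, and put $h=f_\xi^{-1}(h')$. Write $\nu_B$ for the normalized restriction of $\nu$ to $B$. By \eqref{three}, the conditional law of $h'$ is at most $2\nu_{B'}$. The conditional law of $h$ is at most
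\[
 \frac{2\,\pi_\xi|_B}{q_\xi(g')\nu(B')}\le2\rho^{-2\theta}\nu_B .
\]
With \eqref{qup}, this gives two bounds for the joint laws on $\mathcal B_r$:
\begin{align}
 \operatorname{law}(g,h,\xi)&\le2\rho^{-2\theta}\,\nu(dg)\,\nu_{B(g,r)}(dh)\,w(\xi)\,\mathbf 1_{\Xi^+(g)}(\xi),\label{fw}\\
 \operatorname{law}(g',h',\xi)&\le4\rho^{-\theta}\,\nu(dg')\,\nu_{B(g',r')}(dh')\,w(\xi)\,\mathbf 1_{\Xi^-(g')}(\xi).\label{bw}
\end{align}

Let $X$ and $X'$ be the traceless parts of $g^{-1}h$ and $g'^{-1}h'$, defined up to sign. Then $X'=\pm a^{-1}Xa$. Since $\nu$ has no atoms, both are almost surely non-zero.

If $\|X'\|\le\|X\|$, then by \eqref{adjoint} and \eqref{arcs} the point $z(a)$ lies in two arcs of length $\rho^{1/3}$ determined by $(g,h)$. By \eqref{fw} and \eqref{nc}, this has probability at most $4\rho^{\kappa/3-2\theta-2\eps}$. If $\|X\|\le\|X'\|$, then $z(a^{-1})$ lies in two such arcs determined by $(g',h')$. By \eqref{bw} and \eqref{nc}, this has probability at most $8\rho^{\kappa/3-\theta-2\eps}$. One of the two cases always occurs, and both exponents are positive. This proves \eqref{ratio}.

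\emph{Step 2: the ratio is rarely very large.} Let $\lambda_\xi$ be the law of $g'$ restricted to the event that $\xi$ takes a given value. Then $\lambda_\xi(B')\le\nu(B)$, so $Z_r\ge e^v$ implies $\lambda_\xi(B')\le e^{-v}\nu(B')$. Cover $G$ by balls of radius $r'/2$ whose triples have bounded overlap. If one of them contains such a point $g'$, its $\lambda_\xi$-measure is at most $e^{-v}$ times the $\nu$-measure of its triple. Summing over the balls and over $\xi$ gives $\Pr(Z_r\ge e^v)\le Ce^{C_0T-v}$. So $Y_r:=\max\{0,\log Z_r+\theta T\}$ satisfies
\[
 \E Y_r\le(\theta+C_0+1)\,T\,\Pr(Z_r>\rho^\theta)+Ce^{-T}.
\]
By \eqref{ratio}, $\limsup_{r\to0}\E Y_r=o(T)$.

\emph{Step 3: iteration.} Fix $T$. Let $h_0,h_1,\ldots$ be the stationary Markov chain in which each consecutive pair has the law of $(g,g')$, and put $r_j=e^{-C_0Tj}$. Telescoping gives
\[
 \log\nu(B(h_J,r_J))\le-\theta TJ+\sum_{j<J}Y^{(j)},
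\]
where $Y^{(j)}$ has the law of $Y_{r_j}$. By Step 2 and Markov's inequality,
\[
 \limsup_{J\to\infty}\ \nu\{h\colon\nu(B(h,r_J))>e^{-\theta TJ/2}\}=o(1).
\]
If $r_{J+1}<\delta\le r_J$ and $J\ge2$, then $e^{-\theta TJ/2}\le\delta^{\theta/3C_0}$. Hence the upper limit as $\delta\to0$ of $\nu\{h\colon\nu(B(h,\delta))>\delta^{\theta/3C_0}\}$ is $o(1)$. It does not depend on $T$, so it is zero. Taking for $\nu_{\delta/2}$ the restriction of $\nu$ to the complement of this set shows that $s(\nu)\ge\theta/3C_0$.
\end{proof}

\subsection{Dimension increment}

\begin{proposition}\label{increment}
Let $0<s_0<1$, and let $c=c(\kappa,s_0)$ be given by Proposition~\ref{multi}. If $\eps<c/20$, then $s(\nu)\notin[s_0,3-s_0]$.
\end{proposition}

\begin{proof}
Suppose that $s=s(\nu)$ lies in this interval, and put $\delta=\rho^4$. Take the minimum of the measures in the definition of $s(\nu)$ at finitely many scales $\rho^{v}$, where $v$ runs through a fine grid in $[2,6]$. This gives $\nu_0\le\nu$ with $|\nu_0|\to1$ and
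\[
 \nu_0(B(h,r))\le\rho^{-\eps}r^s\qquad(h\in G,\ \rho^6\le r\le\rho^2).
\]
Partition $G$ into Borel cells $I$ with $B(g_I,\rho^3/5)\subset I\subset B(g_I,\rho^3/2)$. On $I$ use the chart $X(h)=\rho^{-3}\log(g_I^{-1}h)$. Let $m_I$ be $\rho^{-3s}$ times the image of $\nu_0|_I$ in this chart. It satisfies the hypothesis on $m$ in Proposition~\ref{multi}. A $(T,u)$-matching at a point of $I$ belongs to $\Xi^+(g_I)$. By \eqref{nc}, the restriction of $w$ to $\Xi^+(g_I)$, with the directions $z(a)$, satisfies the hypothesis on $\zeta$.

For $\xi\in\Xi^+(g_I)$, call $h\in I$ \emph{$\xi$-heavy} if
\[
 \nu_0\big(I\cap f_\xi^{-1}B(f_\xi h,2\delta)\big)>\rho^{c/2}\delta^s .
\]
Take a maximal set of heavy points whose images under $f_\xi$ are more than $4\delta$ apart. It has at most $\nu_0(I)\rho^{-c/2}\delta^{-s}=|m_I|\rho^{-s-c/2}$ elements. If $h,\tilde h\in I$ have images within $4\delta$, then $\log(h^{-1}\tilde h)=aYa^{-1}$ with $\|Y\|\le5\delta$. By the Baker--Campbell--Hausdorff formula,
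\[
 X(\tilde h)-X(h)=\rho^{-3}aYa^{-1}+O(\rho^3).
\]
By \eqref{adjoint} this lies in $Ce^u\,\mathrm{Box}_{z(a)}$, in the notation \eqref{box}. So in the chart the heavy points are covered by at most $|m_I|\rho^{-s-c}$ translates of $\mathrm{Box}_{z(a)}$. Proposition~\ref{multi} gives
\[
 \sum_{\xi\in\Xi^+(g_I)}w(\xi)\,\nu_0\{h\in I\colon h\text{ is $\xi$-heavy}\}\le\rho^c\,\nu_0(I).
\]

Take the law of $(g,\xi)$ on $\cE_T$, multiply it by $\frac{d\nu_0}{d\nu}(g)$, and remove the pairs in which $g$ is $\xi$-heavy. The resulting measure is at most $\nu_0\times w$, and its mass tends to one. Let $\nu_1\le\nu$ be its image under $(g,\xi)\mapsto f_\xi(g)$.

Consider a ball $B(h,\delta)$. Only $\xi\in\Xi^-(h)$ contribute to its $\nu_1$-measure. For each of them, $f_\xi^{-1}B(h,\delta)$ has diameter at most $Ce^u\rho^3$, so it meets $\rho^{-o(1)}$ cells. In each cell its non-heavy points have $\nu_0$-measure at most $\rho^{c/2}\delta^s$. Therefore
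\[
 \nu_1(B(h,\delta))\le\rho^{c/2-2\eps-o(1)}\delta^s\le\delta^{s+c/16}.
\]
The scales $\delta=e^{-4T}$ form a geometric progression, so $s(\nu)\ge s+c/16$. This is absurd.
\end{proof}

\subsection{The volume bound}

\begin{lemma}\label{volume}
$s(\nu)\le2+\tau+\eps$.
\end{lemma}

\begin{proof}
Let $S_\xi$ be the set of points at which $\xi$ is a $(T,u)$-matching. By \eqref{align}, every $h$ in its $\rho$-neighborhood satisfies $|h|\le u+1$ and $d(hz(a),z(b))\le\rho^{1-o(1)}$. Haar measure is invariant under left multiplication by rotations, so this neighborhood has volume at most $\rho^{1-o(1)}$. Thus $S_\xi$ is covered by $\rho^{-2-o(1)}$ balls of radius $\rho$. The pairs with $S_\xi\ne\emptyset$ have total weight at most $CT^2\rho^{-\tau-\eps}$. For $s$ and $\nu_\rho$ as in the definition of $s(\nu)$, Proposition~\ref{process} now gives
\[
 1-o(1)\le\sum_\xi w(\xi)\,\nu_\rho(S_\xi)\le\rho^{\,s-2-\tau-\eps-o(1)} .\qedhere
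\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{core}]
Put $s_0=\min\{\kappa/(30C_0),(1-\tau)/2\}$ and $c=c(\kappa,s_0)$. Neither depends on $\eps$. Choose $\eps$ smaller than each of $\sigma(\mu_1,\mu_2)-\tau$, $\kappa/100$, $c/20$ and $(1-\tau)/2$. Lemma~\ref{atoms}, Proposition~\ref{positive} and Lemma~\ref{volume} give $s(\nu)\in[s_0,3-s_0]$. This contradicts Proposition~\ref{increment}.
\end{proof}

\section{Oscillations of the Lyapunov exponent}\label{s7}

\subsection{A logarithmic potential}

For non-elementary $\mu',\mu''$ consider
\[
 U(g):=\iint\log|gx\wedge y|\,d\eta_{\mu'}(x)\,d\eta_{\mu''^{-1}}(y),
\]
where $x,y$ are unit vectors and $gx$ is not normalized. Suppose that $U(I)$ is finite. We have
\[
 |ax\wedge y|=\|ax\|\,d(ax,y)=\|a^{-1}y\|\,d(x,a^{-1}y),
\]
and $L(\mu''^{-1})=L(\mu'')$. So stationarity and \eqref{furst} give $\int U\,d\mu'=L(\mu')+U(I)$ and $\int U\,d\mu''=L(\mu'')+U(I)$. Hence
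\begin{equation}\label{identity}
 L(\mu')-L(\mu'')=\int U\,d(\mu'-\mu'').
\end{equation}
Regularity of $U$ therefore passes to $L$. The next proposition goes in the opposite direction. It uses the analytic dependence of $L$ on the weights, an idea of Peres~\cite{Pe}.

\begin{proposition}\label{converse}
Let $\mu$ be finitely supported in the interior of a compact set $K$, and assume that its support generates a dense semigroup. If $L$ is $\alpha$-H\"older on a neighborhood of $\mu$ in $\Prob(K)$, and $0<\alpha'<\alpha\le1$, then $m_g(\mu,\mu^{-1};r)\le Cr^{\alpha'}$, locally uniformly in $g\in G$.
\end{proposition}

\begin{proof}
Let $U$ be the potential for $\mu'=\mu''=\mu$. For $h\in K$ put $\mu_{\theta,h}=(1-\theta)\mu+\theta\delta_h$ and $F_h(\theta)=L(\mu_{\theta,h})$. The Markov operator of $\mu_{\theta,h}$ on $C^\beta(\bP^1)$ is affine in $\theta$, with bounds uniform in $h$. By the spectral gap, its normalized leading eigenfunctional is holomorphic in $\theta$ near $0$. By \eqref{furst}, the functions $F_h$ thus extend to uniformly bounded holomorphic functions on a fixed disk $|\theta|<2\theta_1$.

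Apply \eqref{identity} with $\mu'=\mu_{\theta,h}$ and $\mu''=\mu$, divide by $\theta$, and let $\theta\downarrow0$. The function $x\mapsto\int\log|gx\wedge y|\,d\eta^-(y)$ is continuous because $d^->0$, and $\eta_{\mu_{\theta,h}}\to\eta^+$ weakly. We obtain
\[
 F_h'(0)=U(h)-\int U\,d\mu .
\]
Let $\delta=\|h-h'\|$ be small, and put $F=F_h-F_{h'}$. After decreasing $\theta_1$, the hypothesis gives $|F|\le C\delta^\alpha$ on $[0,\theta_1]$. On this interval $F$ is within $\delta$ of its Taylor polynomial of some degree $N\le C\log(1/\delta)$. Markov's inequality for polynomials gives $|F'(0)|\le CN^2\delta^\alpha$. So $U$ is $\alpha'$-H\"older on $K$.

Let $h$ lie in the interior of $K$, and let $m$ be the law of the angle $\psi$ from $hx$ to $y$ under $\eta^+\times\eta^-$. The function
\[
 V(\phi)=\int\log|1-e^{2i(\phi-\psi)}|\,dm(\psi),\qquad\operatorname{Im}\phi\ge0,
\]
is the Poisson integral of its boundary values. For real $\phi$ it equals $U(R_\phi h)$ plus a constant, where $R_\phi$ is the rotation by $\phi$. So the boundary values are $\alpha'$-H\"older near $0$, and $V(ir)-V(0)\le Cr^{\alpha'}$. On the other hand, for small $r$,
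\[
 V(ir)-V(0)=\frac12\int\log\Big(e^{-2r}+\frac{(1-e^{-2r})^2}{4\sin^2\psi}\Big)\,dm(\psi)\ge-r+\frac14\,m\{|\sin\psi|\le r\}.
\]
This proves the bound for $m_h$, locally uniformly in the interior of $K$.

Given any $g$, density provides a product $a$ of matrices in $\supp\mu$ such that $ga^{-1}$ is interior to $K$. If $p$ is the probability of the corresponding word, then $\eta^+\ge p\,a_*\eta^+$. Hence $m_{\tilde g}\le p^{-1}m_{\tilde ga^{-1}}$ for all $\tilde g$, and the bound holds near $g$.
\end{proof}

\subsection{The three obstructions}

\begin{proposition}\label{obstructions}
Let $0\le\theta\le1/2$, and let $\mu_i'\ge(1-\theta)\mu_i$ be finitely supported probability measures. If $m_g(\mu_1',\mu_2';r)=O(r^\alpha)$ locally uniformly in $g$, then
\[
 \alpha\le\min\{1,\ d_1^++d_2^+,\ \sigma(\mu_1,\mu_2)\}+4\Lambda\theta,
\]
where $\Lambda$ is the constant of Proposition~\ref{lengths} for $\mu_1$ and $\mu_2$.
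\end{proposition}

\begin{proof}
The average of $m_g$ over the rotations $g$ is comparable to $r$, so $\alpha\le1$. For the other two bounds we use $\mu_i'^{*k}\ge e^{-2\theta k}\mu_i^{*k}$, and \eqref{shadow} for $\mu_i'$.

By Proposition~\ref{onewalk}, for each $t$ there is a ball $B(x_i,e^{-t})$ of $\eta_{\mu_i}$-measure $e^{-d_i^+t+o(t)}$. By Proposition~\ref{lengths}, with $k=\lceil\Lambda t\rceil$, the elements with $|a|\ge2t$ and $d(z(a),x_i)\le2e^{-t}$ have $\mu_i^{*k}$-measure at least $e^{-d_i^+t-o(t)}$. Hence
\[
 \eta_{\mu_i'}(B(x_i,3e^{-t}))\ge e^{-(d_i^++2\Lambda\theta)t-o(t)}.
\]
Taking for $g$ the rotation that sends $x_1$ to $x_2$ gives $\alpha\le d_1^++d_2^++4\Lambda\theta$.

Finally, suppose that the series defining $\sigma$ diverges for some $g$ and some $s<1$. For infinitely many integers $t$, the pairs $(a,gag^{-1})$ with $t\le|a|<t+1$ then have $\cG_1\times\cG_2$-measure at least $t^{-2}e^{-st}$. By Proposition~\ref{lengths}, for some $k,l\le\Lambda t$ they have $\mu_1^{*k}\times\mu_2^{*l}$-measure at least $e^{-st-o(t)}$. By \eqref{align} and \eqref{shadow},
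\[
 m_g(\mu_1',\mu_2';Ce^{-t})\ge e^{-(s+4\Lambda\theta)t-o(t)}.
\]
Thus $\alpha\le s+4\Lambda\theta$.
\end{proof}

\section{Proof of the results}\label{s8}

\subsection{Proof of Theorem~\ref{thmB}}

The upper bound follows from Theorem~\ref{core} and Proposition~\ref{stable}. For the last statement, apply Proposition~\ref{obstructions} with $\theta=0$ to $(\mu_1,\mu_2)$ and to $(\mu_1^{-1},\mu_2^{-1})$.\qed

\subsection{Proof of Theorem~\ref{thmA}}

For the pair $(\mu,\mu^{-1})$ we have $\Theta=\min\{1,d^++d^-,\sigma(\mu,\mu^{-1})\}$.

Let $0<\alpha<\Theta$. Let $K\supset\supp\mu$ be compact, and enlarge it so that it contains $I$ and is closed under inversion. Apply Theorem~\ref{thmB} with an exponent in $(\alpha,\Theta)$. It gives
\[
 \iint|gx\wedge y|^{-\alpha}\,d\eta_{\mu'}(x)\,d\eta_{\mu''^{-1}}(y)\le C
\]
for all $g\in K$ and all $\mu',\mu''\in\Prob(K)$ near $\mu$. Since $\log(1+v)\le v^\alpha/\alpha$,
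\[
 \big|\log|gx\wedge y|-\log|hx\wedge y|\big|\le\alpha^{-1}\|g-h\|^\alpha\big(|gx\wedge y|^{-\alpha}+|hx\wedge y|^{-\alpha}\big).
\]
So $U$ is finite and $\alpha$-H\"older on $K$, uniformly in $\mu',\mu''$. By \eqref{identity} and Jensen's inequality, $|L(\mu')-L(\mu'')|\le CW(\mu',\mu'')^\alpha$. This proves $\alpha_\mu\ge\Theta$, whether or not $\mu$ is uniformly hyperbolic.

Conversely, let $L$ be $\alpha$-H\"older around $\mu$, with respect to a neighborhood $K$ of $\supp\mu$. Every tuple in $\SL_2(\R)$ which is not uniformly hyperbolic is a limit of tuples having an elliptic product (see~\cite[Proposition 6]{Yo} and~\cite{ABY}). Choose such a tuple in the interior of $K$. The trace of the product is a non-constant analytic function of the tuple, so we may arrange that the product has infinite order. Let $\tilde\mu$ be uniform on this tuple, and put $\mu_\theta=(1-\theta)\mu+\theta\tilde\mu$.

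The closed semigroup generated by $\supp\mu_\theta$ is unbounded and contains a conjugate $O$ of $\mathrm{SO}(2)$. It is a group, because $a^{-1}\in OaO$ for every $a$. As $O$ is a maximal subgroup, the semigroup is all of $\SL_2(\R)$. For small $\theta>0$, the function $L$ is $\alpha$-H\"older near $\mu_\theta$ in $\Prob(K)$. Propositions~\ref{converse} and~\ref{obstructions} now give $\alpha\le\Theta+4\Lambda\theta$. Let $\theta\to0$.\qed

\subsection{Proof of Corollary~\ref{corA}}

Item 1 holds because $d^\pm\le\dim\eta^\pm$. For item 2, let $a$ be the product of the given word. Then $\eta^\pm\ge p^k(a^{\pm k})_*\eta^\pm$ and $\|a^{\pm k}\|\ge\lambda^k$, so \eqref{shadow} gives $d^\pm\le\log(1/p)/(2\log\lambda)$.

For item 3, the series defining $\sigma(\mu,\mu^{-1})$ is $\sum_a\cG_\mu(a)\cG_\mu(ga^{-1}g^{-1})\|a\|^{2s}$. The bijection $a\mapsto ga^{-1}g^{-1}$ changes norms by a bounded factor, so the Cauchy--Schwarz inequality gives $\sigma\ge s_2$. If $\mu$ is invariant under inversion, $g=I$ gives equality. If it is invariant under transposition, take the rotation by $\pi/2$, for which $ga^{-1}g^{-1}$ is the transpose of $a$.\qed

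\subsection{Proof of Corollary~\ref{corB}}

The measure $\mu_E$ is non-elementary for every $E$, see~\cite{BL}, and $W(\mu_E,\mu_{E'})\le|E-E'|$. Exchanging the two coordinates conjugates each transfer matrix $\left(\begin{smallmatrix}v-E&-1\\1&0\end{smallmatrix}\right)$ to its inverse, so $d^+=d^-$. The statement about $L$ now follows from the first half of the proof of Theorem~\ref{thmA}. By the Thouless formula, local H\"older continuity with exponent less than $1$ passes from $L$ to the integrated density of states~\cite[Lemma 10.3]{GS}.\qed

\section{Appendix: a multislicing estimate}\label{s9}

Proposition~\ref{multi} below is a variant of the multislicing theorem of B\'enard and He~\cite{BH}. We need an exceptional set which is small relative to the total mass, so we include a proof. It starts from Bourgain's projection theorem~\cite{Bo10}, in the form of~\cite[Theorem 1]{He}. Write $N_\rho$ for the covering number at scale $\rho$.

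\begin{theorem}[Bourgain, He]\label{bourgain}
Given $\kappa>0$ and $0<s<3$, there is $c_1>0$ such that the following holds for small $\rho$. Let $A$ be a subset of the unit ball of $\R^3$ with $N_\rho(A)\ge\rho^{-s+c_1}$, and let $\zeta$ be a probability measure on unit vectors. Assume that for all $r\ge\rho$, all $x$ and all unit vectors $v$,
\[
 N_\rho(A\cap B(x,r))\le\rho^{-c_1}r^\kappa N_\rho(A),\qquad\zeta\{e\colon|\langle e,v\rangle|\le r\}\le\rho^{-c_1}r^\kappa .
\]
Then for $e$ outside a set of $\zeta$-measure at most $\rho^{c_1}$, every $A'\subset A$ with $N_\rho(A')\ge\rho^{c_1}N_\rho(A)$ satisfies $N_\rho(\langle A',e\rangle)\ge\rho^{-s/3-c_1}$.
\end{theorem}

After halving, the same $c_1$ works for nearby $s$. So it can be chosen uniformly on compact subsets of $(0,3)$.

For $z\in\bP^1$ define linear maps on $\mathfrak{sl}_2$, of ranks one and two, by $\pi_1^z(X)=z\wedge Xz$ and $\pi_2^z(X)=Xz$. Put
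\begin{equation}\label{box}
 \mathrm{Box}_z:=\{X\colon\|X\|\le1,\ \|\pi_2^zX\|\le\rho,\ |\pi_1^zX|\le\rho^2\}.
\end{equation}

\begin{proposition}\label{multi}
Given $\kappa>0$ and $0<s_0<1$, there is $c>0$ such that the following holds for small $\rho$ and all $s\in[s_0,3-s_0]$. Let $m$ be a measure on the unit ball of $\mathfrak{sl}_2$ with
\[
 m(B(X,r))\le\rho^{-c}r^s\qquad(X\in\mathfrak{sl}_2,\ \rho^2\le r\le1).
\]
Let $\zeta$ be a measure on a finite set of indices $\xi$, with directions $z_\xi\in\bP^1$, such that
\[
 \zeta\{\xi\colon d(z_\xi,y)\le r\}\le\rho^{-c}r^\kappa\qquad(y\in\bP^1,\ \rho\le r\le1).
\]
If each $E_\xi$ is a union of at most $|m|\rho^{-s-c}$ translates of $\mathrm{Box}_{z_\xi}$, then $\int m(E_\xi)\,d\zeta\le\rho^c|m|$.
\end{proposition}

\begin{proof}
We write $x\gtrsim y$ for $x\ge\rho^{O(c)}y$, where the implied constant depends only on $\kappa$, and $x\approx y$ when $x\gtrsim y\gtrsim x$. Note that $|\zeta|\le\rho^{-c}$.

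\emph{Step 1: projections lose little.} Let $S$ be a $\rho$-separated subset of a bounded ball, and $k\in\{1,2\}$. We claim that for $\xi$ outside a set of $\zeta$-measure $\rho^{4c}$,
\begin{equation}\label{sub}
 N_\rho(\pi_k^{z_\xi}S')\gtrsim(\#S)^{k/3}\qquad\text{for every }S'\subset S\text{ with }\#S'\ge\rho^{4c}\#S .
\end{equation}
Otherwise, choose a violating set $S_\xi$ for each exceptional $\xi$, and draw three exceptional indices independently according to $\zeta$. By Jensen's inequality, the intersection $S^*$ of the three sets has expected size at least $\rho^{12c}\#S$. Two of the three directions are within $r=\rho^{24c/\kappa}$ of each other with probability at most $3\rho^{19c}$. So there is a triple with $r$-separated directions $z_1,z_2,z_3$ and $\#S^*\gtrsim\#S$.

The forms $\pi_1^z$, and the lines $\ker\pi_2^z$, run through non-degenerate conics. By the Vandermonde determinant, the three forms $\pi_1^{z_i}$ and the three lines $\ker\pi_2^{z_i}$ each give a basis with determinant at least $r^3/C\gtrsim1$. Therefore $\prod_iN_\rho(\pi_1^{z_i}S^*)\gtrsim\#S^*$. By the Loomis--Whitney inequality, also $\prod_iN_\rho(\pi_2^{z_i}S^*)\gtrsim(\#S^*)^2$. This contradicts the choice of the sets $S_\xi$ if the implied constant in \eqref{sub} is large enough.

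\emph{Step 2: a uniform piece.} Suppose that the conclusion of the proposition fails. Then $|\zeta|\ge\rho^c$. Use nested grids of \emph{large} and \emph{small} cubes, with sides comparable to $\rho$ and $\rho^2$. The small cubes of mass below $\rho^7|m|$ have total mass at most $C\rho|m|$, and we discard them. Sort the others dyadically, first by mass and then by the number of cubes of the same class in their large cube.

There are $O(\log^2\rho)$ classes. So we find a family $A$ of small cubes, all with mass in some interval $[y,2y]$, such that
\[
 \int m(A\cap E_\xi)\,d\zeta\ge\rho^{2c}|m|.
\]
It occupies $N_1$ large cubes, each containing between $N_2$ and $2N_2$ members of $A$. In particular $m(A)\ge\rho^{3c}|m|$. The hypothesis on $m$ gives
\begin{equation}\label{ratios}
 \frac1{|m|}\gtrsim1,\qquad\frac{N_1}{|m|\rho^{-s}}\gtrsim1,\qquad\frac{N_1N_2}{|m|\rho^{-2s}}\gtrsim1 .
\end{equation}

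\emph{Step 3: counting boxes.} Call a large cube \emph{rich} for $\xi$ if $E_\xi$ meets a proportion at least $\rho^{4c}$ of its members of $A$. The $\zeta$-integral of the proportion of rich cubes is at least $\rho^{2c}/5$.

Apply Step 1 with $k=1$ inside each large cube, rescaled by $\rho^{-1}$. Call a rich cube \emph{usable} for $\xi$ if $\xi$ is not exceptional for it. The integral of the proportion of usable cubes is at least $\rho^{2c}/6$. So the indices with at least $\rho^{4c}N_1$ usable cubes have measure greater than $\rho^{4c}$. One of them, say $\xi$, is not exceptional for Step 1 applied with $k=2$ to the $N_1$ large cubes.

For this $\xi$ we can select $\gtrsim N_1^{2/3}$ usable cubes whose images under $\pi_2^{z_\xi}$ are $C\rho$-separated. A translate of $\mathrm{Box}_{z_\xi}$ meets at most one of them. The image of a translate under $\pi_1^{z_\xi}$ has length at most $2\rho^2$, so each usable cube meets $\gtrsim N_2^{1/3}$ of the translates forming $E_\xi$. Hence
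\begin{equation}\label{count}
 |m|\rho^{-s}\gtrsim N_1^{2/3}N_2^{1/3}.
\end{equation}

\emph{Step 4: the gain.} By \eqref{count}, the product of the three ratios in \eqref{ratios} is $\lesssim1$. So each of them is $\approx1$. This means that $|m|\approx1$, $N_1\approx N_2\approx\rho^{-s}$ and $y\approx\rho^{2s}$. For $\rho\le r\le1$, a ball of radius $r\rho$ then meets $\lesssim r^sN_2$ members of $A$.

If $c$ is small, the rescaled content of each large cube therefore satisfies the hypotheses of Theorem~\ref{bourgain}, with $\min\{s_0,\kappa/2\}$ in place of $\kappa$. By \eqref{arcs}, so does the distribution of the forms $\pi_1^{z_\xi}$ under $\zeta/|\zeta|$. The resulting $c_1$ depends only on $\kappa$ and $s_0$. Take $c<c_1/5$, and repeat Step 3 using Theorem~\ref{bourgain} in place of the case $k=1$ of Step 1. This replaces $N_2^{1/3}$ in \eqref{count} by $\rho^{-s/3-c_1}$, and gives $\rho^{-s}\gtrsim\rho^{-s-c_1}$. For $c$ small compared with $c_1$, this is a contradiction.
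\end{proof}

\end{document}
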